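\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newcommand{\Ot}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}

\title{Rainbow Hamilton cycles in dense graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An edge coloring is $k$-bounded if no color appears more than $k$ times, and a subgraph is rainbow if its edges have distinct colors. A problem of Erd\H{o}s and Stein asks for the largest $k$ such that every $k$-bounded coloring of $K_n$ contains a rainbow Hamilton cycle. Albert, Frieze and Reed proved in 1995 that $k=n/64$ suffices. We show that the answer is $(\frac12-o(1))n$. More generally, for every $d>\frac12$ we determine the optimal bound for graphs of minimum degree $dn$: it is $\big(\frac18(1+\sqrt{2d-1})^2-o(1)\big)n$. We also prove that an $n\times n$ array in which every symbol occurs at most $(1-o(1))n$ times has a Latin transversal. This gives the optimal constant in a theorem of Erd\H{o}s and Spencer.
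\end{abstract}

\section{Introduction}

A \emph{Hamilton cycle} is a cycle that visits all vertices of a graph. By Dirac's theorem, minimum degree $n/2$ forces one in a graph on $n\ge3$ vertices. One way to measure the robustness of this theorem is to declare some pairs of edges to be in conflict, and to ask for a Hamilton cycle containing no such pair. Krivelevich, Lee and Sudakov \cite{KLS} proved that one exists when the conflicts are between incident edges and each edge has at most $10^{-16}n$ conflicts at each of its endpoints. They asked for the best constant. For minimum degree $(\frac12+o(1))n$, Behague, Di Braccio, Granet and Lo \cite{BDGL} placed it between $\frac18$ and $\frac16$.

Here we study the classical version of this question, in which the conflicts come from a coloring and need not be between incident edges.

\begin{defn}
An edge coloring is \emph{$k$-bounded} if every color is used on at most $k$ edges. A subgraph is \emph{rainbow} if no two of its edges have the same color.
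\end{defn}

The colorings are not assumed to be proper. The following problem is attributed to Erd\H{o}s and Stein.

\begin{prob}\label{prob}
What is the largest $k=k(n)$ such that every $k$-bounded coloring of $K_n$ contains a rainbow Hamilton cycle?
\end{prob}

Erd\H{o}s, Ne\v{s}et\v{r}il and R\"odl \cite{ENR} showed that $k(n)$ tends to infinity. Hahn and Thomassen \cite{HT} proved $k(n)=\Omega(n^{1/3})$ and conjectured linear growth. After Frieze and Reed \cite{FR} reached $\Omega(n/\log n)$, the conjecture was proved by Albert, Frieze and Reed \cite{AFR}. Their bound $n/64$ is the best we know of for general colorings. In the other direction $k(n)<\lceil n/2\rceil$, since a $\lceil n/2\rceil$-bounded coloring may use only $n-1$ colors. Hahn conjectured that $n/2$-bounded colorings always contain a rainbow Hamilton path, but this was disproved by Pokrovskiy and Sudakov \cite{PS}. The bound $(\frac12-o(1))n$ is known to suffice for proper colorings \cite{MPS}, and for colorings whose monochromatic stars are all small \cite{KKKO}.

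We solve Problem \ref{prob} asymptotically. In the next three theorems $\xi>0$ is an absolute constant and $n$ is sufficiently large.

\begin{thm}\label{thm:complete}
Every $(n/2-n^{1-\xi})$-bounded coloring of $K_n$ contains a rainbow Hamilton cycle.
\end{thm}

Coulson and Perarnau \cite{CP} extended the theorem of Albert, Frieze and Reed to graphs of minimum degree $n/2$, with a small constant, and showed that this constant cannot exceed $\frac18$. For proper $n/8$-bounded colorings of such graphs, Peng and Yan \cite{PY} found Hamilton cycles with $n-o(n)$ colors. We determine the optimal constant at every density above $\frac12$. Put
\[
\mu(d)=\tfrac18\big(1+\sqrt{2d-1}\big)^2,
\]
so that $\mu(\frac12)=\frac18$ and $\mu(1)=\frac12$.

\begin{thm}\label{thm:dirac}
Let $G$ be an $n$-vertex graph of minimum degree at least $dn$, where $d\ge\frac12+n^{-\xi}$. Every $(\mu(d)n-n^{1-\xi})$-bounded coloring of $G$ contains a rainbow Hamilton cycle.
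\end{thm}

The constant $\mu(d)$ is best possible for every fixed $d\in(\frac12,1)$. To see this, extend the example of \cite{CP} as follows. Let $s=\sqrt{2d-1}$ and $u=(1-s)/2$. Join an independent set of size $un$ completely to a graph $H$ on $(1-u)n$ vertices that is regular of degree $(d-u)n+O(1)$. A Hamilton cycle uses at least $sn$ edges of $H$, and $H$ has $\mu(d)sn^2+O(n)$ edges. Now color $H$ evenly with $sn-1$ colors, and give all other edges distinct new colors.

The bipartite form of the problem concerns arrays. A \emph{Latin transversal} of an $n\times n$ array is a set of $n$ cells with distinct rows, columns and symbols. Erd\H{o}s and Spencer \cite{ES} introduced the lopsided local lemma to show that one exists if every symbol occurs at most $(n-1)/16$ times. The constant was improved to $27/256$ in \cite{BFPS}. Chakraborti, Christoph, Hunter, Montgomery and Petrov \cite{CCHMP} found partial transversals of size $n-o(n)$ when every symbol occurs $n$ times. The addition table of $\mathbb Z_n$, for even $n$, shows that a full transversal need not exist in that case.

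\begin{thm}\label{thm:array}
Every $n\times n$ array in which each symbol occurs at most $n-n^{1-\xi}$ times has a Latin transversal.
\end{thm}

All three theorems follow from one rounding statement. We view a nonnegative $V\times V$ matrix $x$ as a weighted digraph whose arcs are the nonzero entries.

\begin{thm}\label{thm:main}
There is $\xi_0>0$ such that the following holds for large $n$ and $n^{-\xi_0}\le\eps\le\frac1{10}$. Let $x$ be a doubly stochastic $n\times n$ matrix with zero diagonal. Suppose that its nonzero entries lie in $[\eps/n,1/(\eps n)]$ and that its second largest singular value is at most $1-\eps$. If the arcs are colored so that every color has total weight at most $1-2\eps$, then there is a rainbow directed Hamilton cycle.
\end{thm}

The difficulty comes from large monochromatic stars. A vertex may see only three colors, so one cannot set aside a random collection of colors for later use. As in \cite{CCHMP}, we first match colors to the centers of their large stars; see also \cite{CVZ} for dependent rounding of matchings. Unlike there, our matching has to serve \emph{every} center. We achieve this by short eviction walks, similar to random-walk insertion in cuckoo hashing \cite{FPSS}. The same walks release the colors needed by our absorbers. The absorbing method is due to R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}, and absorbers of the shape we use appear, for example, in \cite{FNNPS}.

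Section \ref{sec:alloc} develops the matching technique. Section \ref{sec:proof} proves the theorems, assuming a lemma on absorbers that is proved in Section \ref{sec:abs}. Section \ref{sec:end} contains some remarks.

\medskip\noindent\textbf{Notation.}
We write $\Ot(X)$ for a quantity of absolute value at most $X(\log n/\eps)^C$, where $C$ is an absolute constant. An event holds \emph{whp} if its probability is $1-n^{-\omega(1)}$, so polynomially many such events hold simultaneously. Let $\delta=1/100$, let $\kappa_1$ be given by Lemma \ref{lem:nibble}, and put
\[
\kappa=\min\{\kappa_1,\delta\}/100,\qquad \theta=n^{-\kappa},\qquad \rho=\theta^2 .
\]
We choose $\xi_0$ last, so small that every factor $\Ot(1)$ below is at most $n^{\kappa/10}$.

\section{Allocations and their modification}\label{sec:alloc}

\subsection{Probabilistic tools}

We use two standard consequences of Freedman's inequality. First, consider a sum of terms in $[0,b]$ whose expectations, given the preceding terms, add up to at most $m$. It is whp at most $2m+b\log^2n$. Second, let $F$ be a function of independent variables. Suppose that, whatever the values of the other variables, resampling the $t$-th one changes $F$ by at most $b$, and by an amount with second moment at most $v_t$. Then whp
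\begin{equation}\label{eq:conc}
|F-\E F|\le\Big(b+\sqrt{\textstyle\sum_tv_t}\Big)\log^2n .
\end{equation}

We also need a theorem of Ehard, Glock and Joos \cite[Theorem 1.2]{EGJ}, in the following weighted form.

\begin{lem}\label{lem:nibble}
There is $\kappa_1>0$ such that the following holds for large $n$. Let $w\ge0$ be a weighting of a hypergraph with at most $n^2$ edges, each of size $2$ or $3$. Suppose that the total weight is at most $1$ at each vertex and at most $n^{-\delta/2}$ at each pair of vertices. Let $\mathcal G$ be a set of at most $n^{10}$ functions $g$ from the edges to $[0,n^{-\delta/2}]$, each with $\sum_ew(e)g(e)\ge n^{-\delta/4}$. Then there is a matching $N$ such that
\[
\sum_{e\in N}g(e)\ge(1-n^{-\kappa_1})\sum_ew(e)g(e)\qquad\text{for all }g\in\mathcal G.
\]
\end{lem}

To obtain this form, replace each edge $e$ by $\lfloor n^4w(e)\rfloor$ copies and pad each copy to size $4$ with new vertices. Then apply the cited theorem with degree bound $n^4$ and codegree exponent $\delta/20$.

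\subsection{Allocations and eviction walks}

Let $x$ be as in Theorem \ref{thm:main}, and let $\chi$ be the coloring. By repeatedly merging two colors of weight at most $\frac13$, we may assume that there are at most $4n$ colors.

Each vertex $v$ has two \emph{ends}, an out-end $v^+$ and an in-end $v^-$. The arc $uv$ has ends $u^+$ and $v^-$, so the arcs at any end have total weight $1$. A \emph{node} is an end or a color. Let $x(a,c)$ be the weight of the arcs of color $c$ at the end $a$. If $x(a,c)\ge n^{-\delta}$, we call $c$ and these arcs \emph{heavy at $a$}. An arc is \emph{light} if it is heavy at neither of its ends.

An end has at most $n^\delta$ heavy colors, and a color is heavy at no more than $2n^\delta$ ends. Hence the arcs heavy at both ends have weight $\Ot(n^{2\delta-1})$ in each color. They form a $\Ot(n^{2\delta-1})$ proportion of $x(a,c)$ whenever $c$ is heavy at $a$.

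Let $x(a,*)$ be the weight of the arcs at $a$ that are not heavy at $a$. We define a probability distribution $p(a,\cdot)$ on the \emph{states} of $a$.
\begin{itemize}
\item If $x(a,*)\ge\rho$, the states are $*$ and the colors heavy at $a$, and $p(a,s)=x(a,s)$.
\item Otherwise the states are the colors heavy at $a$, and $p(a,c)=x(a,c)/(1-x(a,*))$.
\end{itemize}
We set $p(a,s)=0$ if $s$ is not a state of $a$. Put $y(c)=\sum_ap(a,c)$, and let $\lambda(c)$ be the weight of the light arcs of color $c$. The preceding estimates give
\begin{equation}\label{eq:slack}
y(c)+\lambda(c)\le1-\eps .
\end{equation}

\begin{defn}
An \emph{allocation} $M$ assigns a state $M(a)$ to every end $a$, using no color twice. If $M(a)=c$ is a color, then $a$ \emph{holds} $c$. A color held by no end is \emph{vacant}.
\end{defn}

Allocations exist by \eqref{eq:slack} and Hall's theorem. Fix one. The \emph{eviction walk} from a color proceeds as follows. If the current color is held by $a$, then $a$ chooses a state according to $p(a,\cdot)$, and the walk moves to that state. The walk stops at $*$ or at a vacant color. If we erase its loops and move each holder one step along the resulting path, the initial color becomes vacant. Let $\ell=100\log n/\eps$.

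\begin{lem}\label{lem:walk}
An eviction walk has more than $\ell$ steps with probability at most $n^{-90}$. If walks are started with total weight at most $\beta$ at each color, then the expected weight of visits to any color is at most $\beta/\eps$. The expected weight of steps in which $a$ chooses $s$ is at most $\beta p(a,s)/\eps$.
\end{lem}
\begin{proof}
Each end holds at most one color. So if every color carries weight at most $\beta$, then after one step the color $c$ carries weight at most $\beta y(c)\le(1-\eps)\beta$. Iterate this, noting that there are at most $4n$ colors.
\end{proof}

An \emph{operation} on $M$ moves some ends to new states and \emph{retires} some ends and colors. Afterwards no color may be held twice, retired ends have no state, and retired colors are neither held nor vacant. An end that is not retired is \emph{active}. Each operation comes with a \emph{support}: a set of nodes that includes all ends moved or retired, and all colors given up, taken or retired. Operations with disjoint supports can be applied together. A \emph{switching} is an operation that retires nothing.

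\begin{lem}\label{lem:switch}
Let $0<t\le1$, and let $(1-\eps/2)tp(a,s)\le m(a,s)\le tp(a,s)$ for all $a,s$. There is a weighted family of switchings, with supports of size $\Ot(1)$, in which those moving $a$ to a state $s\ne M(a)$ have total weight between $m(a,s)-n^{-50}$ and $m(a,s)$.
\end{lem}
\begin{proof}
Let $m(a)=\sum_sm(a,s)$. Consider the walk on ends which, from $a$, chooses $s$ with probability $m(a,s)/m(a)$. It moves to the holder of $s$ if there is one, and otherwise stops. Put $m^-(b)=\sum_am(a,M(b))$ if $b$ holds a color, and $m^-(b)=0$ otherwise. Then $m^-(b)\le(1-\eps)t\le(1-\eps/2)m(b)$.

Start walks at each $b$ with weight $m(b)-m^-(b)$. The visits to $b$ then have total weight $m(b)$, so the step in which $a$ chooses $s$ has total weight $m(a,s)$. The walks surviving $j$ steps have weight at most $2n(1-\eps/2)^j$. Discard those with more than $2\ell$ steps, and split every other walk into a path and cycles. Moving the ends along any one of these paths or cycles is a switching.
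\end{proof}

\subsection{Balanced allocations}

We describe an allocation, possibly with retired nodes, by the following \emph{variables}. Each belongs to one node.
\[
Y_{a,c}=\frac{\mathbf 1[a\text{ holds }c]}{p(a,c)},\qquad
Y_c=\frac{\mathbf 1[c\text{ is vacant}]}{1-y(c)},\qquad
Z_a=\mathbf 1[a\text{ is active}].
\]
Also let $Y_a=\mathbf 1[M(a)=*]/x(a,*)$ if $x(a,*)\ge\rho$, and $Y_a=Z_a$ otherwise. Thus $Y_a,Y_c\le1/\rho$ and $Y_{a,c}\le n^\delta$.

An arc of color $c$ is \emph{thin at $a$} if $x(a,c)<n^{\delta/2-1}$, and \emph{thick at $a$} otherwise. Put $\bar x(a)=\max\{x(a,*),\rho\}$. The following sums are called \emph{tests}. In each of them $a$ and $b$ denote the two ends of the arc $e$.
\begin{itemize}
\item[(T1)] For $c$ heavy at $a$: the sum of $x(e)Y_b/x(a,c)$ over the arcs of color $c$ at $a$ that are not heavy at $b$.
\item[(T2)] For each $a$: the sum of $x(e)Y_{b,\chi(e)}/\bar x(a)$ over the arcs at $a$ that are heavy only at $b$.
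\item[(T3)] For each $a$: the two sums of $x(e)Y_bY_{\chi(e)}/\bar x(a)$, over the light arcs that are thick at $a$ and over those that are thin at $a$.
\item[(T4)] For each $c$: the two sums of $x(e)Y_aY_b$, over the light arcs of color $c$ that are thick at some end and over those that are thin at both ends.
\item[(T5)] For each $a$: the sum of $x(e)Z_b/\bar x(a)$ over the light arcs that are thin at $a$.
\end{itemize}
If $F$ is one of the quadratic tests (T3) or (T4), we also count as tests its two \emph{linear parts} $F_1,F_2$, obtained by deleting one of the two variables from every term. We write $\alpha_e$ for the coefficients of a test, and call $\sigma=\sum_e\alpha_e\le1$ its \emph{mass}.

Consider a weighted family of operations on an allocation $M$, of total weight at most $n$. In a \emph{round} we draw $n$ independent samples. Each sample equals an operation $O$ with probability $\mathrm{weight}(O)/n$, and is otherwise empty. We apply the samples whose supports meet the support of no other sample.

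We say that the family has \emph{intensity} $t\le\theta$ and \emph{losses} $r_i\in[0,t]$ if three conditions hold. The supports have size $\Ot(1)$. Each node lies in supports of total weight $O(t)$. Finally, for each variable $Y$ of each node $i$, the changes $\Delta_OY$ satisfy
\begin{equation}\label{eq:drift}
\begin{split}
\sum_O\mathrm{weight}(O)\,\Delta_OY&=t(1-Y)-r_i\pm n^{-40},\\
\sum_O\mathrm{weight}(O)\,|\Delta_OY|&=\Ot(t)(Y+1).
\end{split}
\end{equation}
Let $J(i,j)$ be the weight of the operations whose support contains both $i$ and $j$. The row sums of $J$ are $\Ot(t)$. For a quadratic test $F$, in which the term of $e$ involves the nodes $i$ and $j$, put $J[F]=\rho^{-2}\sum_e\alpha_eJ(i,j)$.

\begin{lem}\label{lem:round}
Whp, a round changes every linear test $F=\sum\alpha_eY_i$ by
\[
t(\sigma-F)-\sum\alpha_er_i\pm\Ot(t^2)(F+1)\pm n^{-\delta/5},
\]
and every quadratic test $F=\sum\alpha_eY_iY_j$ by
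\[
t(F_1+F_2-2F)-\sum\alpha_e(r_iY_j+r_jY_i)\pm\Ot(t^2)(F+F_1+F_2+1)\pm J[F]\pm 2n^{-\delta/5}.
\]
\end{lem}
\begin{proof}
Whatever its value, a sample is applied with probability $1-\Ot(t)$. Together with \eqref{eq:drift}, this gives the expected change of a linear test. For a product, write
\[
\Delta(Y_iY_j)=Y_i\Delta Y_j+Y_j\Delta Y_i+\Delta Y_i\Delta Y_j.
\]
In the expectation of the last term, two different samples contribute $\Ot(t^2)(Y_i+1)(Y_j+1)$, and a single sample contributes at most $\rho^{-2}J(i,j)$.

For concentration, let $L_i$ be the largest possible effect of node $i$ on the test. For (T1), (T2) and (T5) we have $\max L_i=\Ot(n^{\delta-1}/\rho)$ and $\sum L_i\le n^\delta$. For the other tests $\max L_i=\Ot(n^{-\delta}/\rho^2)$ and $\sum L_i=\Ot(\rho^{-2})$.

Fix all samples but one, and compare with the outcome in which that one is empty. The applied operations have disjoint supports, so the remaining sample affects $\Ot(1)$ nodes. It affects node $i$ only if its support contains $i$, or meets the support of the applied operation containing $i$. This has probability $\Ot(1/n)$. So \eqref{eq:conc} applies with $b=\Ot(\max L_i)$ and $\sum v_t=\Ot(\max L_i\cdot\sum L_i)\le n^{-\delta/2}$.
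\end{proof}

\begin{lem}\label{lem:balanced}
There are an allocation $M$ and a symmetric matrix $J\ge0$ with row sums $\Ot(1)$ such that every linear test equals $\sigma\pm\Ot(\rho)$, and every quadratic test $F$ equals $\sigma\pm\Ot(\rho)\pm J[F]$.
\end{lem}
\begin{proof}
For any allocation, Lemma \ref{lem:switch} with $m=\rho p$ gives a family of intensity $\rho$ with zero losses. Indeed, the indicator $I$ of $M(a)=s$ has total weighted change $\rho(p(a,s)-I)$, up to a negligible error. The formula for $Y_c$ follows by summing over $a$.

Start from any allocation and perform $2\log^2n/\rho$ such rounds, each with an outcome as in Lemma \ref{lem:round}. Let $J$ be the sum of the matrices of these rounds. Note that $n^{-\delta/5}\le\rho^2$.

In each round, the error $|F-\sigma|$ of a linear test is multiplied by at most $1-\rho/2$, and then increased by $\Ot(\rho^2)$. It is initially at most $n$, so it is $\Ot(\rho)$ throughout the second half of the process. In that half, the error of a quadratic test is multiplied by at most $1-\rho$ in each round. It is then increased by $\Ot(\rho^2)$ and by that round's share of $J[F]$. The claim follows.
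\end{proof}

\section{Proofs of the theorems}\label{sec:proof}

We first deduce the three applications.

\begin{proof}[Proof of Theorems \ref{thm:complete}, \ref{thm:dirac} and \ref{thm:array}]
Let $\xi=\xi_0/6$ and $\alpha=n^{-\xi}$. For Theorems \ref{thm:complete} and \ref{thm:array}, give every arc of the complete digraph weight $1/(n-1)$. Color $uv$ by the color of the edge $\{u,v\}$, or by the symbol in cell $(u,v)$, respectively. Then apply Theorem \ref{thm:main} with $\eps=\alpha/4$.

For Theorem \ref{thm:dirac}, replace each edge of $G$ by two opposite arcs of its color. Let $\varphi=2\mu(d)$, $\tau=\alpha^2/100$ and $k(v)=1-\tau\deg(v)/n$. We claim that some nonnegative weighting of the arcs has row and column sums $k(v)$, and entries at most $(1/\varphi+4\tau/\alpha)/n$. By the max-flow min-cut theorem, it suffices to show that
\begin{equation}\label{eq:cut}
(1/\varphi+4\tau/\alpha)\,e(A,B)/n\ge k(A)-k(V\setminus B)
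\end{equation}
for all vertex sets $A,B$. Here $e(A,B)$ counts the arcs from $A$ to $B$.

Both sides are symmetric in $A$ and $B$, so let $|A|=an\le|B|=(1-u)n$. Then $e(A,B)\ge a(d-u)n^2$, and the right side of \eqref{eq:cut} is at most $(a-u+\tau u)n$. We may assume that $a>(1-\tau)u$. Then $d-u\ge\alpha/2$ and $a\ge u/2$, so $\tau u\le(4\tau/\alpha)a(d-u)$.

It remains to check that $a(d-u)\ge\varphi(a-u)$. This is clear for $a\le u$, and the inequality is linear in $a$. At $a=1-u$ the difference of its two sides is $\big(u-\frac12(1-\sqrt{2d-1})\big)^2\ge0$. This proves the claim.

Add $\tau/n$ to every arc to obtain a doubly stochastic matrix $x$. Its entries are at most $(1/\varphi+\alpha/20)/n$, so every color has weight at most $1-\alpha$. Any two vertices have at least $2\alpha n$ common neighbors, so all entries of $xx^T$ are at least $2\alpha\tau^2/n$. Theorem \ref{thm:main} therefore applies with $\eps=\alpha\tau^2$.
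\end{proof}

We turn to Theorem \ref{thm:main}.

\begin{defn}\label{def:abs}
An \emph{absorber} is a pair of directed paths $Q,Q'$ with the same first vertex and the same last vertex, and with the following properties.
\begin{itemize}
\item[(i)] $V(Q')\subset V(Q)$, and the remaining vertices of $Q$ form a subpath $S$ from $z_0$ to $z_1$, called the \emph{spare path}. Let $f_0$ be the arc of $Q$ entering $z_0$, and $f_1$ the arc of $Q$ leaving $z_1$.
\item[(ii)] Both $Q$ and $Q'\cup S$ are rainbow.
\item[(iii)] If $f_0$ is heavy at $z_0^-$, then its color does not appear on $Q'\cup S$. The same holds for $f_1$ and $z_1^+$.
\end{itemize}
An operation \emph{installs} the absorber if it retires exactly the following nodes: the colors of $Q\cup Q'$, and all ends of $V(Q)$ except the in-end of the first vertex and the out-end of the last. Its support must contain all ends of $V(Q)$.
\end{defn}

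The next lemma is proved in Section \ref{sec:abs}.

\begin{lem}\label{lem:abs}
For every allocation $M$ there are $h=\Ot(1)$ and a random experiment which succeeds with probability at least $1-n^{-1/6}$. On success it yields an absorber and an operation installing it, with support of size $\Ot(1)$. Moreover:
\begin{itemize}
\item[(a)] Each node lies in the support with probability $\Ot(1/n)$. The end $a$ is moved to $s$ with probability $\Ot(p(a,s)/n)$.
\item[(b)] $\sum_a|\mathbb P(a\text{ is retired})-h/n|=\Ot(n^{-1/6})$.
\item[(c)] The arcs $f_0,f_1$, with their vertices $z_0,z_1$, are defined even on failure, together with two sets $A_0,A_1$ of colors. Up to a factor $1\pm n^{-10}$ in probabilities, the pairs $(f_0,A_0)$ and $(f_1,A_1)$ are independent, and each $f_i$ has distribution $x/n$. For all $z$ and $c$ we have $\mathbb P(c\notin A_i\mid z_i=z)\ge1/\Ot(1)$.
\item[(d)] Suppose that vacant colors $c(z)$ are assigned to some of the vertices $z$. For $i=0,1$, the probability that $c(z_i)$ lies in the support but not in $A_i$ is at most $n^{-1/6}$.
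\end{itemize}
\end{lem}

Fix $M$ and $J$ as in Lemma \ref{lem:balanced}. Independently of all other choices, declare each color \emph{reserved} with probability $\eps/4$.

\subsection{Step I: installing absorbers}

We perform one more round. Let $\gamma=\theta(\eps/\log n)^C$, where $C$ is a large absolute constant. The family consists of three kinds of operations.

First, take the operations of Lemma \ref{lem:abs}, with weight $\gamma n$ times their probability. Let $r_a$ be the weight of those that retire the end $a$, and put $r=\gamma h$. Then $r_a=\Ot(\gamma)$ and
\begin{equation}\label{eq:ra}
\sum_a|r_a-r|\le n^{5/6}.
\end{equation}

Second, add operations that vacate a color $c$ along an eviction walk of at most $\ell$ steps and then retire $c$. Choose their weights so that $c$ is retired with total weight
\[
\sum_ar_ap(a,c)+\beta(1-y(c)).
\]
By (a), this is possible for all $c$ with one value $\beta=\Ot(\gamma)$.

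By (a) and Lemma \ref{lem:walk}, the operations chosen so far move $a$ to $s$ with weight $\Ot(\gamma)p(a,s)$. For large $C$, this is at most $\eps\theta p(a,s)/4$, and also $r_a,\beta\le\eps\theta/4$. So, third, Lemma \ref{lem:switch} supplies switchings that bring this weight up to $(\theta-r_a)p(a,s)$ for all $s\ne M(a)$, up to an error of $n^{-50}$.

The indicator $I$ of $M(a)=s$ now has total weighted change $\theta(p(a,s)-I)-r_ap(a,s)$. Summing over $a$ and subtracting the retirements, the indicator $I$ that $c$ is vacant has total weighted change $\theta(1-y(c)-I)-\beta(1-y(c))$. Thus the family has intensity $\theta$, with loss $r_a$ at the end $a$ and loss $\beta$ at every color.

Let $M'$ be the outcome of the round, and add the matrix of the round to $J$. In all tests other than (T4) and its linear parts, each end has coefficient $\Ot(n^{\delta-1}/\rho)$. For these tests, \eqref{eq:ra} lets us replace $r_a$ by $r$ with error at most $\rho$. Since $\theta^2=\rho$, Lemma \ref{lem:round} shows that whp the tests have the following values at $M'$:
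\begin{equation}\label{eq:after}
\begin{array}{ll}
(1-r)\sigma\pm\Ot(\rho)&\text{for (T1), (T2), (T5) and the end parts of (T3)},\\
(1-\beta)\sigma\pm\Ot(\rho)&\text{for the color parts of (T3)},\\
(1-r)(1-\beta)\sigma\pm\Ot(\rho)\pm J[F]&\text{for (T3)},\\
\text{at most }\sigma+\Ot(\rho)+J[F]&\text{for (T4)},\\
\text{at most }2&\text{for the linear parts of (T4)}.
\end{array}
\end{equation}

We next show that many spare paths can join any two ends. Let $s$ be a state of an end $a$, and let $f$ be an arc. Let $z$ be the in-end of $f$ if $a$ is an out-end, and the out-end of $f$ otherwise. Suppose that there is an arc $e$ with ends $a$ and $z$ that is not heavy at both. Suppose also that either $s=\chi(e)$, or $s=*$ and $e$ is not heavy at $a$. Then put
\[
\pi_{a,s}(f)=\frac{n\,x(e)}{x(a,s)}\cdot
\begin{cases}
1&\text{if $e$ is heavy at $a$},\\
\mathbf 1[\chi(f)=\chi(e)]/x(z,\chi(e))&\text{if $e$ is heavy at $z$},\\
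(4/\eps)\,Y_{\chi(e)}(M)\,\mathbf 1[\chi(e)\text{ is reserved}]&\text{if $e$ is light}.
\end{cases}
\]
In all other cases put $\pi_{a,s}(f)=0$. We have $\pi_{a,s}=\Ot(n^\delta/\rho)$. By the color parts of (T3) at $M$ and by \eqref{eq:conc}, whp the reserved colors are such that $\pi_{a,s}$ has mean $1\pm\Ot(\rho)$ under $x/n$, for all $a$ and $s$.

A \emph{task} consists of an out-end $a$ with a state $s$, and an in-end $a'$ with a state $s'$. For an outcome $O$ of the experiment, put $\Pi(O)=\pi_{a,s}(f_0)\pi_{a',s'}(f_1)$. If $\Pi(O)>0$, the \emph{joining arcs} are the arcs from $a$ to $z_0^-$ and from $z_1^+$ to $a'$. The colors of the light joining arcs are the \emph{joining colors}. They are reserved, and vacant in $M$.

Call $O$ \emph{clean} if it is a success and its joining colors are distinct and outside its support. Let $O^+$ be its support together with its joining colors. Call a clean sampled absorber \emph{usable} if no other sample has support meeting $O^+$. A usable absorber is installed, and its joining colors are vacant in $M'$.

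\begin{lem}\label{lem:pool}
Whp, for every task, the sum of $\Pi$ over the usable absorbers is at least $\gamma n/\Ot(1)$. Its sum over those with any given joining color is $\Ot(n^{-\delta}/\rho)\gamma n$.
\end{lem}
\begin{proof}
If the first joining arc is light, then $\pi_{a,s}(f_0)$ depends only on $z_0$, and similarly for the second. By (c), the outcomes whose joining colors avoid the corresponding sets $A_i$ therefore contribute at least $1/\Ot(1)$ to $\E\Pi$. Failure and the events in (d) contribute $\Ot(n^{2\delta-1/6}/\rho^2)$.

The light arcs of one color at an end have weight at most $n^{-\delta}$. So the outcomes with a given joining color contribute $\Ot(n^{-\delta}/\rho)$, and so do those with two equal joining colors. Hence clean outcomes contribute at least $1/\Ot(1)$. As $\Pi\le n^{3\delta}$, Chernoff's inequality gives both assertions for the clean sampled absorbers.

It remains to bound the part that is not usable. Let $\nu$ be the distribution of clean outcomes, weighted by $\Pi$. By (a) and the last paragraph, a given node lies in $O^+$ with $\nu$-probability $\Ot(n^{-\delta}/\rho)$. For a sample $O_t$, let $B_t$ be the $\nu$-probability that $O^+$ meets the support of $O_t$. The $B_t$ are independent and of size $\Ot(n^{-\delta}/\rho)$, and their means add up to $\Ot(\theta)$. So whp $\sum_tB_t=\Ot(\theta)$.

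Now expose the samples in order. The clean absorbers for which $O^+$ meets the support of an earlier sample whp have total $\Pi$-value $\Ot(\theta)\gamma n$. Reversing the order gives the same bound for later samples.
\end{proof}

\subsection{Step II: covering most ends}

In this step all variables are evaluated at $M'$. For an arc $e$ with ends $a,b$ and color $c$, define
\[
w(e)=\frac{x(e)Y_{a,c}Y_b}{1-r}\ \text{ if $e$ is heavy only at $a$},\qquad
w(e)=\frac{x(e)Y_aY_bY_c}{(1-r)(1-\beta)}\ \text{ if $e$ is light}.
\]
Arcs that are heavy at both ends get weight $0$. An arc of positive weight has active ends. Its color is held by the end at which it is heavy, or is vacant if the arc is light.

If the terms $J[F]$ in \eqref{eq:after} were absent, then (T1)--(T4) and \eqref{eq:slack} would give
\begin{equation}\label{eq:frac}
\begin{split}
&\text{every active end has $w$-weight }1\pm\Ot(\rho),\\
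&\text{every vacant color has $w$-weight at most }1-\eps/2.
\end{split}
\end{equation}
Indeed, (T1) controls the arcs heavy at $a$, while (T2) and (T3) control the other arcs at $a$. The latter have $w$-weight $\Ot(\rho)$ if $x(a,*)<\rho$. We now modify $w$ so that \eqref{eq:frac} holds.

At most $n^{1-\delta/2}$ colors are thick at any end, and any color is thick at no more than $2n^{1-\delta/2}$ ends. The row sums of $J$ are $\Ot(1)$, and $x(e)=\Ot(1/n)$. So every quadratic test on thick arcs has $J[F]=\Ot(n^{-\delta/2}\rho^{-3})\le\rho$.

The sum of $J[F]$ over all tests (T3) is at most $\rho^{-3}n^{-\delta}\sum_{b,c}J(b,c)=\Ot(n^{1-\delta}\rho^{-3})$. Over all tests (T4) it is $\Ot(\rho^{-2})$. Call an end or a color \emph{exceptional} if its quadratic test on thin arcs has $J[F]>\rho$. There are at most $n^{1-3\delta/4}$ exceptional nodes.

Set $w(e)=0$ on each light arc that is thin at an exceptional end. Do the same on each light arc that is thin at both ends and has an exceptional color.

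Now let $a$ be an exceptional end in state $*$, and let $\sigma$ be the mass of its thin test. Consider the coefficients $\alpha_e$ of this test. By \eqref{eq:after}, the arcs with vacant colors have total coefficient at least $\eps\sigma/2-\Ot(\rho)$. By (T5), the arcs whose other end is retired have total coefficient $\Ot(\theta)\sigma+\Ot(\rho)$. So either $\sigma=\Ot(\rho)$, or the arcs with a vacant color and an active other end have total coefficient at least $\eps\sigma/4$. In the latter case, add total weight $\sigma$ to these arcs, in proportion to $x$. Each receives $\Ot(1/(\rho n))$.

Apart from the intended changes, each node is affected by at most
\[
n^{1-3\delta/4}\cdot\Ot(n^{\delta/2-1}\rho^{-2})\le\rho .
\]
So \eqref{eq:frac} now holds. Every arc has $w$-weight $\Ot(n^{\delta-1}/\rho)$, and the light arcs of one color at one end have $w$-weight $\Ot(n^{-\delta}/\rho^2)$.

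A \emph{unit} is an installed absorber, or a vertex that lies in none. Each unit has one active in-end and one active out-end, and whp there are at least $n/2$ units. Give the units independent uniform labels in $\{1,\dots,K\}$, where $K=\lceil1/\rho\rceil$. Keep only the arcs that go from some label $i$ to label $i+1$, and discard the light arcs with reserved colors. Multiply the remaining weights by $K$, and those of light arcs also by $1/(1-\eps/4)$.

We apply \eqref{eq:conc} to the labels and the reserved colors, and then scale all weights by a factor $1-\Ot(\rho)$. Whp this gives a weighting $w'$ in which all active ends and vacant colors have weight at most $1$. Each active end has weight at least $1-\Ot(\rho)$, except for in-ends with label $1$ and out-ends with label $K$.

Regard a heavy arc as the set of its two ends, and a light arc as the set of its two ends and its color. In this hypergraph every pair has $w'$-weight at most $n^{-\delta/2}$. Write each linear test in the variables of ends as $F=\sum_aF_a$, where $F_a$ is the contribution of the end $a$. Then $F\le2$ and $F_a=\Ot(n^{-\delta}/\rho)$. Whp the ends with label $1$ or $K$ contribute $O(\rho)$.

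Apply Lemma \ref{lem:nibble} to the functions $g(e)=F_a+F_b$, where $a,b$ are the ends of $e$. Tests with $\sum w'(e)g(e)<n^{-\delta/4}$ have $F=\Ot(\rho)$ and may be omitted. We obtain a matching $N$ such that the set $U$ of active ends not covered by $N$ satisfies
\begin{equation}\label{eq:left}
\sum_{a\in U}F_a=\Ot(\rho)\quad\text{for every such test $F$}.
\end{equation}
The arcs of $N$ have distinct colors. Since labels increase along them, they arrange the units into $m$ disjoint directed paths. Whp $m\ge\rho n/5$, because every unit with label $1$ begins a path. The set $U$ consists of the first in-end and the last out-end of each path.

\subsection{Step III: closing the cycle}

For two different paths $i$ and $j$, consider the task formed by the last out-end of $i$ and the first in-end of $j$, with their states in $M'$. Choose a usable absorber for it at random, with probability proportional to $\Pi$. A \emph{resource} is an installed absorber or a color. For a fixed resource, let $P(i,j)$ be the probability that it is the chosen absorber or one of its joining colors. By Lemma \ref{lem:pool}, $P(i,j)\le n^{-\delta/2}$. We claim that
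\begin{equation}\label{eq:load}
\sum_{i,j}P(i,j)=\Ot(\rho^2n/\gamma).
\end{equation}

For an arc $f$, we have $\sum_{a}\pi_{a,M'(a)}(f)=\Ot(\rho n)$, where $a$ ranges over the out-ends in $U$ or over the in-ends in $U$. Indeed, the three cases in the definition of $\pi$ are bounded by applying \eqref{eq:left} at the end $z$ to (T2), to (T1) and to the end parts of (T3), respectively. With Lemma \ref{lem:pool}, this gives \eqref{eq:load} when the resource is an absorber.

Now let the resource be a color $c$. Distinct installed absorbers have distinct vertices $z_0$. Sum $\pi_{a,M'(a)}(f_0)$ over the out-ends $a\in U$ and the installed absorbers for which the first joining arc is light and has color $c$. By \eqref{eq:left} for a linear part of (T4), the result is $\Ot(\rho n)$. Summing over the in-ends gives another factor $\Ot(\rho n)$, and normalizing gives a factor $\Ot(1/(\gamma n))$. The second joining arc is symmetric, so \eqref{eq:load} follows.

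Arrange the $m$ paths in a uniformly random cyclic order. Any $k\le m/2$ given ordered pairs are all consecutive with probability at most $(2/m)^k$. So the moments of $\sum P(i,j)$ over consecutive pairs, up to order $m/2$, are at most those of the sum in which each pair is present independently with probability $2/m$. By \eqref{eq:load}, whp this sum is $\Ot(\rho/\gamma)=\Ot(\theta)\le\frac1{100}$ for every resource. Fix such an order.

Let the $m$ consecutive pairs choose their absorbers independently. Each choice uses at most three resources. For two pairs, consider the bad event that their choices share a resource. The bad events involving any one pair have total probability at most $3/100$. So by the Lov\'asz local lemma, there is a choice in which no resource is shared.

Join each consecutive pair of paths through the spare path of its absorber, using the two joining arcs. Traverse each chosen absorber by $Q'$, and every other installed absorber by $Q$. The result is a Hamilton cycle. Its colors are of four kinds.
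\begin{itemize}
\item A color held in $M'$ appears only on an arc at its holder, and the cycle has one arc at each end.
\item An unreserved vacant color appears only on a light arc of $N$, and so at most once.
\item A reserved vacant color appears only as a joining color, and so at most once.
\item A retired color appears only in the absorber that retired it, or on a joining arc heavy at $z_0^-$ or $z_1^+$ that has taken the color of $f_0$ or $f_1$. By Definition \ref{def:abs}, it appears at most once.
\end{itemize}
Thus the cycle is rainbow, and Theorem \ref{thm:main} is proved. \qed

\section{Absorbers}\label{sec:abs}

In this section we prove Lemma \ref{lem:abs}. Fix an allocation $M$. We first find colors at a single vertex that can be vacated simultaneously, and then join many vertices by a rapidly mixing walk.

\subsection{Colors at one vertex}

A color $c$ is \emph{big at $a$} if $x(a,c)\ge n^{-2/5}$. The \emph{type} of an arc at its end $a$ is its color if that is big at $a$, and is $\circ$ otherwise. The weights at $a$ induce a distribution $q_a$ on types. Let $R=\lceil1000\log n/\eps^2\rceil$.

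A \emph{kit} at a vertex $v$ is generated as follows. Draw $R$ independent \emph{tickets} from $q_{v^-}$ and $R$ from $q_{v^+}$. From each ticket that is a color, run an independent eviction walk, treating the colors held by $v^-$ and $v^+$ as vacant. The kit is \emph{good} if the following hold.
\begin{itemize}
\item Every walk has at most $\ell$ steps.
\item Every color is visited by at most $(1-\eps)R$ of the walks.
\item If $a\in\{v^-,v^+\}$ and $x(a,*)<\rho$, then fewer than $\eps R$ tickets at $a$ are not colors heavy at $a$.
\end{itemize}

\begin{lem}
A kit is good with probability at least $1-n^{-80}$.
\end{lem}
\begin{proof}
Take one ticket at each end of $v$, and let $g_j(c)$ be the expected total number of visits to $c$ within the first $j$ steps of their walks. If $g_j\le1$ everywhere, then
\[
g_{j+1}(c)\le x(v^-,c)+x(v^+,c)+\sum_{a\ne v^\pm}p(a,c)\le1-\tfrac32\eps .
\]
Here we used that $c$ has weight at most $1-2\eps$, that $p(a,c)\le(1+2\rho)x(a,c)$, and that the arcs counted twice have weight $\Ot(n^{2\delta-1})$. By induction this bound holds for all $j$. The lemma follows from Hoeffding's inequality and Lemma \ref{lem:walk}.
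\end{proof}

The steps of the walks of a good kit form a digraph on colors. Call a color \emph{terminal} if it is treated as vacant, or if some walk steps from it to $*$. A set of tickets is \emph{independent} if those among them that are colors can be joined to terminals by vertex-disjoint paths. Such a system of paths is a \emph{linkage}. Once the ends of $v$ give up their states, moving the holders along a linkage vacates the colors of all these tickets.

The independent sets form a matroid: it is a gammoid in which the $\circ$-tickets are coloops. By Menger's theorem and the second condition above,
\begin{equation}\label{eq:rank}
\text{every set $T$ of tickets has rank at least }\frac{|T|}{(1-\eps)R}.
\end{equation}
So there are no loops, and each parallel class has at most $(1-\eps)R$ members. The tickets at either end have rank at least $2$, and all the tickets together have rank at least $3$. A \emph{cross pair} consists of one ticket at each end.

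\begin{lem}\label{lem:kit}
A good kit has the following properties.
\begin{itemize}
\item[(i)] For every color $c$, some independent cross pair has a linkage avoiding $c$.
\item[(ii)] There is a distribution on independent cross pairs $(i,j)$, with uniform marginals, that gives each such pair probability at least $R^{-3}$.
\item[(iii)] For each end $a$ of $v$ there is a distribution on triples $(k;i,j)$, with uniform marginals, such that $i,j$ are tickets at $a$, $k$ is a ticket at the other end, and $\{k,i,j\}$ is independent. We allow $i=j$.
\end{itemize}
In (ii) and (iii), the doubly stochastic matrix $R\cdot\mathbb P(i,j)$ has second singular value at most $1-1/\Ot(1)$.
\end{lem}
\begin{proof}
(i) Delete $c$ and the tickets whose walks visit it. At least $(1+\eps)R$ tickets remain, so both ends are represented. The proof of \eqref{eq:rank} shows that in the new matroid they have no loops and rank at least $2$. Hence some cross pair is independent.

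(ii) Consider the bipartite graph of independent cross pairs. Let $T$ be a nonempty proper subset of one side. If $T$ has rank at least $2$, it is adjacent to the whole other side. Otherwise it lies in a parallel class, and has at least $|T|+\eps R$ neighbors. In both cases it has more than $|T|$ neighbors. So the graph is connected, and every edge lies in a perfect matching. Average one such matching for each edge.

(iii) Start with the triples $(k;i,i)$, where $(k,i)$ is distributed as in (ii). For each independent set $\{k,i,j\}$ with $i\ne j$ at $a$ and $k$ at the other end, move mass $R^{-5}$ from each of $(k;i,i)$ and $(k;j,j)$ to each of $(k;i,j)$ and $(k;j,i)$. The marginals do not change, and each original triple retains at least half its mass.

We claim that the pairs $\{i,j\}$ used here form a connected graph. Let $W$ be the span of the tickets at the other end. If $W$ has rank at least $3$, every independent pair at $a$ is used. Otherwise $W$ has rank $2$, and some ticket at $a$ lies outside $W$. Every such ticket is joined to all tickets at $a$ that are not parallel to it. In both cases the graph is connected.

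Thus, in (ii) and (iii), the matrix has entries at least $R^{-4}$ on a connected spanning bipartite graph between its rows and columns. This gives a spectral gap of $R^{-O(1)}$.
\end{proof}

A \emph{visit} consists of a uniformly random vertex, a kit there, and tickets chosen from the kit. It is a \emph{pass} if the tickets are chosen as in (ii), and a \emph{turn} at the out-end or the in-end if they are chosen as in (iii). For a kit that is not good, we choose the tickets independently and uniformly.

In a good kit we also select a linkage for the chosen tickets. To do so, pick a uniformly random color among those visited by the walks, and avoid it if possible.

Finally, for each of the two or three chosen tickets, draw an arc at the corresponding end according to $x$, conditioned on having the type of that ticket. These draws are independent, even when $i=j$. Each arc drawn has distribution $x/n$.

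\subsection{A mixing walk}

A pass defines a Markov transition from its entering arc to its leaving arc, and also one in the reverse direction. A turn at $a$ defines a transition between its two arcs at $a$. All these transitions preserve $x/n$. A \emph{trail} is a sequence of transitions in which each arc is left at the end opposite to the one at which it was entered.

\begin{lem}\label{lem:mix}
There is $L=\Ot(1)$ such that after any trail of $L$ transitions, started from any arc, each arc $e$ has probability $(1\pm n^{-30})x(e)/n$.
\end{lem}
\begin{proof}
First fix the vertex of a transition from $e$ to $e'$. Let $g(e)$ and $g'(e')$ have mean $0$ and variance at most $1$ at that vertex. Averaging over the arcs of each type turns them into functions of the tickets. Given the kit, let $m,m'$ be their empirical means and $s,s'$ their empirical standard deviations. Lemma \ref{lem:kit} gives
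\[
|\E\,g(e)g'(e')|\le\E\big(|mm'|+(1-\eta_0)ss'\big),\qquad\eta_0=1/\Ot(1).
\]
We have $\E m^2\le1/R$ and $\E(m^2+s^2)\le1$, and likewise for $g'$. By Cauchy--Schwarz the right side is at most $1-\eta$, where $\eta=\eta_0/2$.

Now work in $L^2(x/n)$, and let $T$ be the operator of a transition. Write a function of mean zero as $g=g_0+g_1$, where $g_0$ is its conditional expectation given the vertex of the transition. Then $Tg_0$ depends only on the entry end of the new arc, and is orthogonal to $Tg_1$. Moreover $\|Tg_0\|=\|g_0\|$ and $\|Tg_1\|\le(1-\eta)\|g_1\|$.

If $\|g_1\|\ge\eps\|g\|/4$, then $T$ contracts $g$ by a factor $1-\Omega(\eta\eps^2)$. Otherwise, use the singular value condition on $x$. It shows that the conditional expectation of $Tg$, given the opposite end, has norm at most $(1-\eps)\|g\|+\eps\|g\|/4$. The next transition $T'$ therefore satisfies $\|T'Tg\|^2\le(1-3\eta\eps/4)\|g\|^2$.

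So every two transitions contract by a factor $1-1/\Ot(1)$. Every arc has stationary probability at least $\eps/n^2$, and the lemma follows.
\end{proof}

\subsection{Proof of Lemma \ref{lem:abs}}

Let $k=10L+1$. The \emph{pattern} is the following digraph. It has vertices $u_i,v_i$ for $i\in\mathbb Z_k$, together with:
\begin{itemize}
\item arcs $u_iv_i$ for $i\ne0$, and a directed path $P$ of length $10L$ from $u_0$ to $v_0$;
\item arcs $u_iv_{i+1}$ for all $i$;
\item directed paths $P_i$ of length $10L$ from $v_i$ to $u_{i+1}$, for all $i$.
\end{itemize}
The interiors of the paths consist of new vertices.

The first and third items form a spanning directed cycle. Since $k$ is odd, the second and third form a directed cycle that misses exactly the interior of $P$. Delete an arc $e^*$ in the middle of $P_0$ from both cycles. The resulting paths will be $Q$ and $Q'$, and the interior of $P$ will be the spare path. The first two items form a closed trail, which turns at every $u_i^+$ and every $v_i^-$.

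\medskip\noindent\textbf{The experiment.}
Assign an arc of $x$ to each arc of the pattern. Assign a turn to each $u_i$ and $v_i$, and a pass to every other vertex. Each visit has a density with respect to independent arcs of distribution $x/n$. Give an assignment the weight $\prod_e(x(e)/n)$ times the product of these densities, and normalize.

By Lemma \ref{lem:mix}, summing over a stretch of $L$ transitions contributes a factor $1\pm n^{-30}$. Given any two vertices of the pattern, we can remove one such stretch from $P$ and one from every $P_i$, avoiding both vertices. What remains is a tree. Hence, up to a factor $1\pm n^{-20}$, each visit has its stated distribution, and any two visits are joined by a stationary Markov chain of visits and arcs. For the first and last interior vertices $z_0,z_1$ of $P$, we can also sum over a stretch in the alternating part of the closed trail. So their visits are independent up to the same factor.

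From the color of each arc that has type $\circ$ at both ends, run an independent eviction walk. The \emph{items} are these arcs and the visits. The \emph{territory} of an item consists of the colors on its walks and their holders. For a visit at $v$, it also includes $v^-$, $v^+$ and the colors they hold. The experiment \emph{succeeds} if all kits are good, all walks have at most $\ell$ steps, and the territories are pairwise disjoint.

\medskip\noindent\textbf{The probability of failure.}
In each item, walks start at a given color with expected number $\Ot(1/n)$. By Lemma \ref{lem:walk}, each node therefore lies in a given territory with probability $\Ot(1/n)$. Also, $a$ chooses $s$ in some walk with probability $\Ot(p(a,s)/n)$.

With probability $1-\Ot(n^{-2/5})$, all kits are good, all walks are short, and every type $t$ of a pattern arc at an end $a$ has $q_a(t)\ge n^{-2/5}$. Restrict to this event.

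Consider two adjacent visits, without their drawn arcs. Their joint density with respect to independent visits is $nx(e)/(q_a(t)q_b(t'))\le n^{4/5}/\eps$, where $e$ is the arc between them and $t,t'$ are its types at its ends $a,b$. This bound persists along the Markov chain, so it holds for any two visits. Two independent territories meet with probability $\Ot(1/n)$. Hence the territories of two given visits meet with probability $\Ot(n^{-1/5})$.

Next consider an arc item and any other item. Condition on the other item, and on the visit through which the chain from it reaches the arc. Let $a$ be the end of the arc at this visit. Its ticket there must be $\circ$. The arc then has any given color with probability at most $n^{-2/5}/q_a(\circ)$. By Lemma \ref{lem:walk}, its walk meets the other territory with probability $\Ot(n^{-2/5})/q_a(\circ)$. The ticket is $\circ$ with probability $q_a(\circ)$, so the overall probability is $\Ot(n^{-2/5})$.

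There are $\Ot(1)$ items. So the experiment fails with probability $\Ot(n^{-1/5})\le n^{-1/6}$.

\medskip\noindent\textbf{The absorber and its installation.}
Suppose that the experiment succeeds. Then all pattern vertices have distinct images. The color of each arc lies in exactly one territory, either as a chosen ticket or as the start of that arc's own walk. In particular, no arc has a color that is big at both its ends.

Independent tickets that are colors are distinct colors. So two arcs can share a color only if they are the two arcs at a turning end, and the color is big at that end. One of them then lies only in $Q$, and the other only in $Q'$. This gives Definition \ref{def:abs}(ii). It also gives (iii), because a heavy color is big.

Let all ends of the absorber give up their states. Move the holders along the selected linkages, and along the loop-erased walks of the arc items. As the territories are disjoint, this vacates all colors of $Q\cup Q'$. Retire these colors, and all ends of the absorber except the two ends of $e^*$.

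Each end $a$ of $e^*$ needs a state. If $e^*$ is heavy at $a$, give $a$ its color, which has been vacated. If not, and $x(a,*)\ge\rho$, give $a$ the state $*$. In the remaining case, more than $(1-\eps)R$ tickets at $a$ are heavy colors. One of them is not parallel to the ticket chosen at the other end of the same vertex. Use a linkage for this pair instead, and give $a$ that color. The support consists of the nodes actually affected, together with all ends of the absorber.

\medskip\noindent\textbf{Properties (a)--(d).}
The territory estimates give (a), apart from the moves of the two ends of $e^*$. Such an end is $a$ and receives $*$ with probability $O(x(a,*)/n)$. It is $a$ and receives $c$ with probability $O(Rx(a,c)/n)$. So (a) holds for these moves too.

For (b), let the pattern have $h+1$ vertices. The image of each is uniform up to a factor $1\pm n^{-20}$. On success, $h$ prescribed out-ends and $h$ prescribed in-ends of the pattern are retired. So (b) follows from the bound on the probability of failure.

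For (c), let $A_i$ be the set of colors on the linkage at $z_i$, or the empty set if that kit is not good. We have already proved the statements on independence and on the distribution of $f_i$. Given $z_i$, a good kit and a color $c$, the pair from Lemma \ref{lem:kit}(i) is chosen with probability at least $R^{-3}$. Its linkage then avoids $c$ with probability at least $1/\Ot(1)$.

For (d), the visit at $z_i$ affects no vacant color outside $A_i$. So if $c(z_i)$ lies in the support but not in $A_i$, it lies in the territory of another item. Adjoin $c(z_i)$ to the territory of the visit at $z_i$. The estimates for failure apply unchanged, since they need only that one of the two territories has size $\Ot(1)$ and that the other rarely contains a given node. This event therefore has probability $\Ot(n^{-1/5})\le n^{-1/6}$. \qed

\section{Concluding remarks}\label{sec:end}

\noindent$\bullet$ We have shown that $n/2-n^{1-\xi}\le k(n)<\lceil n/2\rceil$, with a very small value of $\xi$. The order of $n/2-k(n)$ remains open. The constructions in \cite{CCHMP}, which give arrays whose largest partial transversal misses $\Omega(\sqrt n)$ rows, suggest that it may be polynomial in $n$.

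\medskip
\noindent$\bullet$ Theorem \ref{thm:dirac} requires minimum degree at least $n/2+n^{1-\xi}$. It does not cover minimum degree exactly $n/2$, where graphs close to a bipartite graph or to two disjoint cliques need not have the spectral gap that we use. We expect the constant $\frac18$ to be correct there as well.

\medskip
\noindent$\bullet$ Theorem \ref{thm:main} gives more for individual graphs. Fix $\alpha>0$. Suppose that $G$ has minimum degree at least $(\frac12+\alpha)n$ and a spanning $r$-regular subgraph, where $r>2\alpha n$. For large $n$, every $(r/2-\alpha n)$-bounded coloring of $G$ has a rainbow Hamilton cycle. To see this, mix the normalized adjacency matrix of the subgraph with a small multiple of the matrix constructed in the proof of Theorem \ref{thm:dirac}. For regular graphs this is asymptotically optimal, by counting colors.

\medskip
\noindent$\bullet$ Our argument uses the fact that the conflicts are given by a coloring, since this is what turns the competition for colors into a matching problem. It would be interesting to find the optimal constant when each edge is in conflict with an arbitrary set of at most $\mu n$ other edges. That setting contains both the colorings studied here and the incompatibility systems of \cite{KLS}.

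\begin{thebibliography}{99}\small
\bibitem{AFR} M. Albert, A. Frieze and B. Reed, Multicoloured Hamilton cycles, \emph{Electron. J. Combin.} 2 (1995), R10.
\bibitem{BDGL} N. Behague, F. Di Braccio, B. Granet and A. Lo, Compatible Hamilton cycles in graphs with large minimum degree, arXiv:2603.21984.
\bibitem{BFPS} R. Bissacot, R. Fern\'andez, A. Procacci and B. Scoppola, An improvement of the Lov\'asz local lemma via cluster expansion, \emph{Combin. Probab. Comput.} 20 (2011).
\bibitem{CCHMP} D. Chakraborti, M. Christoph, Z. Hunter, R. Montgomery and T. Petrov, Almost-full transversals in equi-$n$-squares, preprint, 2024.
\bibitem{CVZ} C. Chekuri, J. Vondr\'ak and R. Zenklusen, Multi-budgeted matchings and matroid intersection via dependent rounding, \emph{Proc. SODA} (2011).
\bibitem{CP} M. Coulson and G. Perarnau, A rainbow Dirac's theorem, \emph{SIAM J. Discrete Math.} 34 (2020).
\bibitem{EGJ} S. Ehard, S. Glock and F. Joos, Pseudorandom hypergraph matchings, \emph{Combin. Probab. Comput.} 29 (2020).
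\bibitem{ENR} P. Erd\H{o}s, J. Ne\v{s}et\v{r}il and V. R\"odl, On some problems related to partitions of edges of a graph, in \emph{Graphs and Other Combinatorial Topics}, Teubner, 1983.
\bibitem{ES} P. Erd\H{o}s and J. Spencer, Lopsided Lov\'asz local lemma and Latin transversals, \emph{Discrete Appl. Math.} 30 (1991).
\bibitem{FNNPS} A. Ferber, R. Nenadov, A. Noever, U. Peter and N. \v{S}kori\'c, Robust Hamiltonicity of random directed graphs, \emph{J. Combin. Theory Ser. B} 126 (2017).
\bibitem{FPSS} D. Fotakis, R. Pagh, P. Sanders and P. Spirakis, Space efficient hash tables with worst case constant access time, \emph{Theory Comput. Syst.} 38 (2005).
\bibitem{FR} A. Frieze and B. Reed, Polychromatic Hamilton cycles, \emph{Discrete Math.} 118 (1993).
\bibitem{HT} G. Hahn and C. Thomassen, Path and cycle sub-Ramsey numbers and an edge-colouring conjecture, \emph{Discrete Math.} 62 (1986).
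\bibitem{KKKO} J. Kim, D. K\"uhn, A. Kupavskii and D. Osthus, Rainbow structures in locally bounded colorings of graphs, \emph{Random Structures Algorithms} 56 (2020).
\bibitem{KLS} M. Krivelevich, C. Lee and B. Sudakov, Compatible Hamilton cycles in Dirac graphs, arXiv:1410.1435.
\bibitem{MPS} R. Montgomery, A. Pokrovskiy and B. Sudakov, Decompositions into spanning rainbow structures, \emph{Proc. London Math. Soc.} 119 (2019).
\bibitem{PY} D. Peng and Z. Yan, Near rainbow Hamilton cycles in dense graphs, preprint, 2024.
\bibitem{PS} A. Pokrovskiy and B. Sudakov, A counterexample to Stein's equi-$n$-square conjecture, \emph{Proc. Amer. Math. Soc.} 147 (2019).
\bibitem{RRS} V. R\"odl, A. Ruci\'nski and E. Szemer\'edi, A Dirac-type theorem for 3-uniform hypergraphs, \emph{Combin. Probab. Comput.} 15 (2006).
\end{thebibliography}

\end{document}
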